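\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\disc}{disc}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Counting irreducible maximal finite subgroups of $\GL_n(\ZZ)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

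\begin{document}
\maketitle

\begin{abstract}
We show that $\GL_n(\ZZ)$ has at most $2^{n^2/16+o(n^2)}$ conjugacy classes of
irreducible maximal finite subgroups, and that this is the true rate of growth
when $n$ runs through the powers of $2$. The same sharp bound holds for the
number of isomorphism classes of invariant lattices in an irreducible rational
representation of degree $n$ of a finite group.
\end{abstract}

\section{Introduction}

Let $m(n)$ be the number of conjugacy classes of maximal finite subgroups of
$\GL_n(\ZZ)$ that act irreducibly on $\QQ^n$. Coulangeon and Nebe \cite{CN} use
Voronoi's theory to list the maximal finite subgroups of the unit group of a
maximal order, and they distinguish unit groups by counting these subgroups.
Their method refines that of Ry\v{s}kov \cite{Rysh} for the order $M_n(\ZZ)$,
where the irreducible groups have received the most attention. By the work of
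Plesken, Pohst and Souvignier \cite{PP,Pl,Sou} the first values of $m(n)$ are
$$1,\ 2,\ 3,\ 6,\ 7,\ 17,\ 7,\ 26,\ 20,\ 46,\ 9 .$$
The irreducible maximal finite subgroups of $\GL_n(\QQ)$ are classified for all
$n\le 31$ \cite{NP,Ne}, but the integral lists cover only $n\leq 11$ and
$n=13,17,19,23$. In this paper we ask how long such lists become.

Our main result (Theorem \ref{main} and Corollary \ref{limit}) is that
$$\limsup_{n\to\infty}\frac{\log_2 m(n)}{n^2}
 \;=\;\lim_{a\to\infty}\frac{\log_2 m(2^a)}{4^a}\;=\;\frac1{16}.$$
The growth is very irregular, since we also show that $\log_2 m(n)=o(n^2)$ when
the largest prime divisor of $n$ tends to infinity. Both upper bounds come from
a sharp form of the Jordan--Zassenhaus theorem (Theorem \ref{JZ}): an irreducible
rational representation of degree $n$ of any finite group contains at most
$2^{n^2/16+o(n^2)}$ isomorphism classes of invariant lattices.

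The proof has two parts. In Sections \ref{orders} and \ref{counting} we show
that, after $2^{o(n^2)}$ choices, an invariant lattice is given by a subgroup of
$H^1(H,N)$, where $H$ is a normal subgroup of small index and $N$ is a known
lattice. In Section \ref{fixed} we prove an optimal inequality for such cohomology
groups, which produces the constant $1/16$. The extremal examples in Section
\ref{examples} are the lattices between two Barnes--Wall lattices. It is well known
that an extraspecial $2$-group preserves all of them (see \cite{NRS,Gr}, and
\cite{HN} for a study of such sandwiched lattices). What we show is that no
irreducible group has substantially more invariant lattices.

Lower bounds of the shape $2^{cn^2}$ go back to Schwarzenberger \cite{Schw}, who
counted crystallographic groups with diagonal, hence reducible, point group.
Samet \cite{Sam} bounds the number of classes of maximal finite subgroups of a
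lattice in a fixed Lie group in terms of its covolume. We know of no earlier
determination of the order of growth of $\log m(n)$. We do not treat reducible
groups or other maximal orders. The classification of the finite simple groups
enters twice, through the list of simple groups whose order involves only the
primes $2,3,5$, and through a counting theorem of Jaikin-Zapirain and Pyber
\cite{JP}.

All logarithms are to base $2$, and all implied constants are absolute. For
$x\geq 3$ we put $\eps(x):=(\log\log x)^2/\log x$.

\section{Invariant lattices}\label{lattices}

Let $V$ be a $\QQ$-vector space of dimension $n$ and let $G\le\GL(V)$ be finite
and irreducible. We write $\Lambda\subset\End(V)$ for the $\ZZ$-span of $G$ and
put $D:=\End_G(V)$. Lattices in $V$ have full rank, and a \emph{$G$-lattice} is a
$G$-invariant lattice. Two $G$-lattices are isomorphic if and only if they lie in
the same $D^\times$-orbit.

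Fix a $G$-invariant positive definite rational form on $V$. For a finitely
generated subgroup $Y\le V$ let $\vol(Y)$ be its covolume in $\RR Y$. The length
of a minimal vector of a lattice $X$ is denoted by $\mu(X)$. The inequalities of
Minkowski and Hadamard give
\begin{equation}\label{MH}
\mu(X)\le\sqrt n\,\vol(X)^{1/n},\qquad \vol(\Lambda v)\le |v|^n
\quad(0\ne v\in V).
\end{equation}
The next lemma is the well known semistability of $G$-lattices (see \cite{Gra}).

\begin{lemma}\label{semi}
Let $X$ be a $G$-lattice and $c\ge1$.
\begin{enumerate}
\item[(a)] If $Y\le X$ has rank $c$, then $\vol(Y)^{1/c}\ge\vol(X)^{1/n}$.
In particular $\mu(X)\ge\vol(X)^{1/n}$.
\item[(b)] If $\pi$ is the orthogonal projection onto a $c$-dimensional subspace
of $V$, then $\vol(\pi X)^{1/c}\le\vol(X)^{1/n}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\vol(Y+Y')\vol(Y\cap Y')\le\vol(Y)\vol(Y')$, the nonzero subgroups $Y$ that
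minimise $\vol(Y)^{1/\dim\QQ Y}$ are closed under sums. The largest one is
$G$-invariant. So it has full rank, and therefore it equals $X$. This is (a).
Part (b) follows from (a) and $\vol(X)=\vol(X\cap\ker\pi)\vol(\pi X)$.
\end{proof}

\begin{lemma}\label{index}
Let $N\subseteq X$ be $G$-lattices and let $0\ne y\in\End(V)$ satisfy
$yX\subseteq N$. Then $[X:N]\le\sigma^n$, where $\sigma$ is the geometric mean of
the nonzero singular values of $y$.
\end{lemma}

\begin{proof}
Let $c$ be the rank of $y$ and $\pi$ the orthogonal projection onto
$(\ker y)^\perp$. By Lemma \ref{semi},
$$\vol(N)^{1/n}\le\vol(yX)^{1/c}=\sigma\vol(\pi X)^{1/c}\le\sigma\vol(X)^{1/n}.
\qedhere$$
\end{proof}

\begin{lemma}\label{few}
There is a subgroup $G_0\le G$ generated by at most $2\log n+1$ elements such that
$\End_{G_0}(V)=D$. It is irreducible and has the same invariant forms as $G$.
\end{lemma}

\begin{proof}
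Let $G$ act by conjugation on the orthogonal complement $Y_0$ of $\RR D$ in
$\End(V\otimes\RR)$. Let $P_g$ be the orthogonal projection of $Y_0$ onto the fixed
space of $g$. As operators on $Y_0$ we have $P_g\le(2+g+g^{-1})/4$, and the average
of the right hand side over $G$ is $1/2$. For a subspace $Y\le Y_0$ with orthogonal
projection $P$ we have $\dim(Y\cap Y_0^g)\le\tr(PP_g)$. So some $g\in G$ fixes a
subspace of $Y$ of dimension at most $\frac12\dim Y$. Since $\dim Y_0<n^2$, we reach
the zero space after $\lceil2\log n\rceil$ such steps. The last assertion holds
because irreducibility and the invariant forms can be read off from the commuting
algebra.
\end{proof}

\section{Fixed points on tori}\label{fixed}

Let a finite group $H$ act on a rational vector space $W$ with $W^H=0$. For an
$H$-lattice $N$ in $W$ put
$$F(H,N):=(W/N)^H\cong H^1(H,N).$$
This is a finite abelian group annihilated by $|H|$. For an invariant subspace
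$W_1$ there is an exact sequence
\begin{equation}\label{exact}
0\to F(H,N\cap W_1)\to F(H,N)\to F(H,N/(N\cap W_1)).
\end{equation}

\begin{lemma}\label{prime}
If the prime $q$ divides $|G|$, then $|F(G,N)|\le q^{n/(q-1)}\le 2^n$ for every
$G$-lattice $N$.
\end{lemma}

\begin{proof}
Write $F(G,N)=X/N$ and apply Lemma \ref{index} to $y=g-1$, where $g\in G$ has order
$q$. Here $\sigma=q^{1/(q-1)}$.
\end{proof}

The number of subgroups of a finite abelian group is governed by the following
quantity.

\begin{definition}
For a finite abelian group $F$, a prime $p$ and $j\geq1$ let
$r_{p,j}(F):=\dim_{\FF_p}p^{j-1}F/p^jF$. Put $\rk F:=\max_p r_{p,1}(F)$ and
$$\|F\|:=\Big(\sum_{p,j}r_{p,j}(F)^2\log p\Big)^{1/2}.$$
\end{definition}

\begin{lemma}\label{norm}
\begin{enumerate}
\item[(a)] If $0\to F_1\to F\to F_2$ is exact, then $\|F\|\le\|F_1\|+\|F_2\|$.
In particular $\|\cdot\|$ does not increase on passing to a subgroup.
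\item[(b)] $\|F\|^2\le\rk F\cdot\log|F|\le(\log|F|)^2$.
\item[(c)] $F$ has at most $2^{\|F\|^2/4}|F|^3$ subgroups.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $p$ and write $r_j:=r_{p,j}(F)$. This sequence is non-increasing.

(a) Put $t_j:=r_{p,j}(F_1)+r_{p,j}(F_2)$. The $p^j$-torsion subgroup of $F$ has
order $p^{r_1+\dots+r_j}$, and taking $p^j$-torsion is left exact. Hence
$r_1+\dots+r_j\le t_1+\dots+t_j$ for all $j$, and partial summation gives
$\sum r_j^2\le\sum r_jt_j$. Multiply by $\log p$, sum over $p$ and apply the
Cauchy--Schwarz inequality.

(b) follows from $\log|F|=\sum_{p,j} r_{p,j}(F)\log p$.

(c) By Birkhoff's formula (see \cite{But}) the number of $p$-subgroups $U$ with
$r_{p,j}(U)=s_j$ for all $j$ is
$$\prod_{j:\,r_j>0}p^{s_{j+1}(r_j-s_j)}
 \binom{r_j-s_{j+1}}{s_j-s_{j+1}}_{\!p}
 \le\prod_{j:\,r_j>0}4p^{s_j(r_j-s_j)}\le\prod_{j:\,r_j>0}4p^{r_j^2/4}.$$
There are at most $r_j+1$ values for $s_j$, and $4(r_j+1)\le p^{3r_j}$ if $r_j>0$.
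\end{proof}

In the next proof we use two facts about simple groups. First, the only nonabelian
simple groups whose order has no prime divisor larger than $5$ are $A_5$, $A_6$ and
$\mathrm{PSp}_4(3)$. Second, by the character tables in \cite{Atlas}:
\begin{itemize}
\item[$(\star)$] In a nontrivial irreducible complex representation of one of these
three groups, or of its double cover, an element of order $5$ fixes a subspace of at
most one third of the dimension.
\end{itemize}

\begin{theorem}\label{half}
Let $1\neq G\le\GL(V)$ be finite and irreducible, and let $N$ be a $G$-lattice. Then
$$\|F(G,N)\|\le n/2,$$
unless $n=1$, or $n=2$ and $G$ is isomorphic to $C_3$ or $S_3$.
\end{theorem}

\begin{proof}
Put $F:=F(G,N)$. If $n=2$ and $G$ is not one of the exceptions, then $G$ contains an
element $g$ of order $4$ or $6$, and $|F|\le\det(1-g)\le2$. So let $n\ge3$ and argue
by induction on $|G|$. If a prime $q\ge7$ divides $|G|$, then
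$\|F\|\le\log|F|<0.47\,n$ by Lemma \ref{prime}. We may therefore assume that $|G|$
has no prime divisor larger than $5$.

Let $R$ be a maximal normal subgroup of $G$, so that $T:=G/R$ is simple. If $R\ne1$,
then the irreducible constituents of $V$ as a $\QQ R$-module are nontrivial and
conjugate under $G$. If they are not among the exceptions, then the induction
hypothesis, \eqref{exact} and Lemma \ref{norm}(a) give $\|F\|\le\|F(R,N)\|\le n/2$.
Two possibilities remain.
\begin{enumerate}
\item[(i)] All constituents of $R$ have dimension $1$. Then $R$ is an elementary
abelian $2$-group, possibly trivial. If $R\neq1$, then $F$ is a $2$-group.
\item[(ii)] All constituents of $R$ have dimension $2$, with image $C_3$ or $S_3$.
Then the Sylow $3$-subgroup $Q$ of $R$ is nontrivial, elementary abelian and normal
in $G$. Hence $V^Q=0$ and $F$ is a $3$-group.
\end{enumerate}
We shall also use that for $g\in G$ of odd order
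\begin{equation}\label{rank2}
r_{2,1}(F)\le\dim(N/2N)^g=\dim V^g .
\end{equation}

\emph{Case 1: $G$ contains an element $g$ of order $5$.}
By Lemma \ref{prime} we have $\log|F|\le0.5805\,n$. As
$\frac37\cdot0.5805<\frac14$, it suffices by Lemma \ref{norm}(b) to show that
$\rk F\le3n/7$. For odd $p$ we have $r_{p,1}(F)\le\log|F|/\log3<0.37\,n$, which
settles (ii). In (i) it remains by \eqref{rank2} to prove that $\dim V^g\le3n/7$.
Here $T$ is $C_5$ or one of the three nonabelian groups above. It acts transitively
on the isotypic components of $V$ as an $R$-module, say $k$ in number.

If $k=1$, then $R\le\{\pm1\}$. For $T=C_5$ we get $V^g=0$. Otherwise the derived
subgroup of $G$ is $T$ or its double cover. It contains $g$ and fixes no nonzero
vector, so $\dim V^g\le n/3$ by $(\star)$.

If $k>1$, then $\dim V^g\le cn/k$, where $c$ is the number of cycles of $g$ on the
components. For $T=C_5$ we have $c/k=1/5$. Otherwise $k\ge5$, and $(\star)$ applied
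to the permutation representation gives $c\le1+(k-1)/3$. Since $c$ is an integer,
this implies $c/k\le3/7$.

\emph{Case 2: only the primes $2$ and $3$ divide $|G|$.}
Then $|T|\le3$, and $V$ embeds in the module induced from a constituent of $R$. In
(i) this forces $n=|T|=3$ and $R\neq1$. An element of order $3$ has a fixed space of
dimension $1$, so the $2$-group $F$ is cyclic by \eqref{rank2}. Also
$|F|\le3^{3/2}$. Thus $|F|\le4$ and $\|F\|^2\le2<9/4$.

In (ii) we have $n\in\{4,6\}$ and $|F|\le3^{n/2}$. If this inequality is strict, then
$\|F\|\le(n/2-1)\sqrt{\log3}<n/2$. We assume $|F|=3^{n/2}$ and derive a
contradiction. The kernels of $Q$ on its at most three constituents are proper
subgroups, and a $3$-group is not a union of three proper subgroups. So some $z\in Q$
fixes no nonzero vector. Write $F=X/N$. The lattice $(z-1)X$ is contained in $N$ and
has index $3^{n/2}$ in $X$, so $N=(z-1)X$. Regard $X$ as a $\ZZ[\omega]$-module,
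where the primitive cube root of unity $\omega$ acts as $z$.

Let $C$ be the centraliser of $z$ in $G$. Every $a\in C$ is congruent to $1$ modulo
$(\omega-1)\End_{\ZZ[\omega]}(X)$. So all cubes and commutators in $C$ are congruent
to $1$ modulo $3$, and by Minkowski's lemma they are trivial. Thus $C$ is an
elementary abelian $3$-group, and it contains $Q$. For $a\in C$ the endomorphism
$(a-1)/(\omega-1)$ of $X$ is diagonalisable with eigenvalues in $\{0,1,1+\omega\}$.
The differences of these numbers are units of $\ZZ[\omega]$, so the projections onto
the eigenspaces of $a$ preserve $X$.

Now let $B$ be a normal subgroup of $G$ with $z\in B\le C$. By what we have just seen,
$X$ is the direct sum of its intersections $X_i$ with the isotypic components of $V$
as a $\QQ B$-module. The group $G$ permutes the $X_i$ transitively, but it acts
trivially on $X/N=\bigoplus X_i/(z-1)X_i$. So there is only one component, and
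$B=\langle z\rangle$. Taking $B=Q$ shows that $\langle z\rangle$ is normal in $G$.
Hence $C$ is normal of index at most $2$, and taking $B=C$ gives $|G|\le6$. This
contradicts $n\ge4$.
\end{proof}

\begin{corollary}\label{normal}
Let $H$ be a normal subgroup of $G$ of index $t<n/2$ and let $N$ be a $G$-lattice.
Then $V^H=0$, and $F:=F(H,N)$ has the following properties.
\begin{enumerate}
\item[(a)] $|F|\le2^n$ and $\|F\|\le n/2$.
\item[(b)] If $n$ has a prime divisor $q>t$, then $\|F\|\le n\log q/(q-1)$.
\end{enumerate}
\end{corollary}

\begin{proof}
As a $\QQ H$-module, $V$ is a direct sum of at most $t$ conjugate irreducible modules
$W$. So $\dim W\ge3$, and (a) follows from Lemma \ref{prime}, Theorem \ref{half} and
\eqref{exact}. In (b), $q$ divides $\dim W=s\,\chi(1)\,[\QQ(\chi):\QQ]$, where $\chi$
is a complex constituent of $W$ and $s\mid\chi(1)$ is its Schur index. If $h$ is the
order of the image of $H$ in $\GL(W)$, it follows that $q$ divides $h\varphi(h)$. So
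$h$ has a prime divisor that is at least $q$. Now use Lemma \ref{prime},
\eqref{exact} and Lemma \ref{norm}(b).
\end{proof}

\section{Maximal orders}\label{orders}

In this section we show that any two $G$-lattices are close to each other up to
isomorphism. Closeness is measured by the metric
$$d(X,Y):=\log[X:X\cap Y]+\log[Y:X\cap Y],$$
which is invariant under $\GL(V)$ and under passing to dual lattices. For the facts
on maximal orders we refer to \cite{Reiner}.

Put $\delta:=\dim_\QQ D$ and $k:=\dim_DV$, so that $n=k\delta$. The algebra
$A:=\QQ\Lambda=\End_D(V)$ is simple of dimension $kn$. Both $A$ and $D$ are stable
under the adjoint involution $*$ of $\End(V)$. For an order in $A$ with $\ZZ$-basis
$(x_i)$ the discriminant $|\det(\tr(x_ix_j))|$ is a positive integer, where $\tr$ is
the trace on $V$. It is also the square of the covolume for the inner product
$\tr(xy^*)$, in which the elements of $G$ have length $\sqrt n$. Hence
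$\disc\Lambda\le n^{kn}$. Fix a maximal order $\Gamma\supseteq\Lambda$ in $A$. Then
\begin{equation}\label{disc}
[\Gamma:\Lambda]\le n^{kn/2},\qquad\disc\Gamma\le n^{kn}.
\end{equation}

\begin{lemma}\label{move}
For every $G$-lattice $L$ and every $a\in\Gamma$ we have $[L+aL:L]\le n^{3n/2}$.
\end{lemma}

\begin{proof}
The right ideal $J:=\{x\in\Lambda\mid ax\in\Lambda\}$ has index at most
$[\Gamma:\Lambda]$ in $\Lambda$. Since $aJL\subseteq L$, the group $(L+aL)/L$ is a
quotient of $L/JL$. Choose a $D$-basis $v_1,\dots,v_k$ of $V$ in the $G$-orbit of a
minimal vector of $L$. The map $\iota(x):=(xv_1,\dots,xv_k)$ is an isomorphism
$A\to V^k$. The lattice $\iota(\Lambda)\subseteq L^k$ is generated by vectors of
length $\sqrt k\,\mu(L)$, so its index in $L^k$ is at most
$(\sqrt k\sqrt n)^{kn}\le n^{kn}$ by \eqref{MH} and Hadamard's inequality. As
$\iota(J)\subseteq(JL)^k$, we obtain
$[L:JL]^k\le n^{kn}[\Lambda:J]\le n^{3kn/2}$.
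\end{proof}

So $L$ is almost invariant under $\Gamma$. That almost invariant objects are close to
invariant ones is a familiar principle, see \cite{BL,KP} and, for modular lattices,
\cite{PR}. We give a direct proof of the version that we need.

\begin{lemma}\label{median}
For every $G$-lattice $L$ there is a $\Gamma$-lattice $M$ with $d(L,M)\le3n\log n$.
\end{lemma}

\begin{proof}
If $k=1$, let $v$ be a minimal vector of $L$ and put $M:=\Gamma v$. By \eqref{MH} and
\eqref{disc} the lattice $\Lambda v$ has index at most $n^{n/2}$ in both $L$ and $M$.

Let $k\ge2$. The orbit of $L$ under $\Gamma^\times$ is finite, because its members lie
between $[\Gamma:\Lambda]\Gamma L$ and $\Gamma L$. For a lattice $X$ in $V$ let
$\Phi(X)$ be the average of $d(X,Y)$ over the lattices $Y$ in this orbit. Units of
$\Gamma$ preserve covolumes, so $\Phi(L)\le3n\log n$ by Lemma \ref{move}. Only
finitely many $X$ satisfy $\Phi(X)\le\Phi(L)$.

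With $\nu:=\log\vol$ we have $d(X,Y)=2\nu(X\cap Y)-\nu(X)-\nu(Y)$ and
$\nu(X+X')+\nu(X\cap X')=\nu(X)+\nu(X')$. Together with
$(X+X')\cap Y\supseteq(X\cap Y)+(X'\cap Y)$ this yields
$$\Phi(X+X')+\Phi(X\cap X')\le\Phi(X)+\Phi(X').$$
So the lattices that minimise $\Phi$ are closed under sums. The largest one, $M$, is
invariant under $\Gamma^\times$, and therefore $d(M,L)=\Phi(M)\le\Phi(L)$. Since
$k\geq2$, the order $\Gamma$ is generated by its units \cite[Lemma 2.1]{CN}. Hence $M$
is a $\Gamma$-lattice.
\end{proof}

\begin{lemma}\label{class}
For any two $\Gamma$-lattices $M_1$ and $M$ there is some $x\in D^\times$ with
$xM_1\subseteq M$ and $[M:xM_1]\le n^{n/2}$.
\end{lemma}

\begin{proof}
The ring $\OO:=\End_\Gamma(M_1)$ is a maximal order in $D$, and
$\fa:=\Hom_\Gamma(M_1,M)$ is a locally principal right $\OO$-ideal with $M=\fa M_1$.
Hence $\vol(M)/\vol(M_1)=\rho^k$, where $\rho$ is the ratio of the covolumes of $\fa$
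and $\OO$ in $D\otimes\RR$.

Let $\Delta$ be the absolute value of the discriminant of $\OO$ for the regular trace
$\Tr$ of $D$. All maximal orders of $A$ have the same discriminant, and one of them is
$M_k(\OO^{\rm op})$. So $\Delta^{k^2}=\disc\Gamma$, and $\Delta\le n^\delta$ by
\eqref{disc}. For the Euclidean norm on $D$ given by
$|x|^2=\tr(xx^*)/n=\Tr(xx^*)/\delta$ the order $\OO$ has covolume
$(\Delta/\delta^\delta)^{1/2}$. By Minkowski's theorem there is some $0\ne x\in\fa$
with $|x|\le\sqrt n\,\rho^{1/\delta}$. The inequality between the arithmetic and
geometric means gives $|\det x|\le|x|^n\le n^{n/2}\rho^k$. Finally
$[M:xM_1]=|\det x|\,\rho^{-k}$.
\end{proof}

\begin{proposition}\label{box}
There is a set of at most $2^{O(n\log n)}$ pairs $(N_0,M_0)$ of $G$-lattices, with
$N_0\subseteq M_0$ and $[M_0:N_0]\le n^{9n}$, such that every $G$-lattice is
isomorphic to one that lies between the two members of some pair.
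\end{proposition}

\begin{proof}
Fix a $\Gamma$-lattice $M_1$. By Lemmas \ref{median} and \ref{class} every $G$-lattice
is isomorphic to some $L$ with $d(L,M_1)\le4n\log n$. Let $v$ be a minimal vector of
$L\cap M_1$. Then $|v|\le n^{9/2}\vol(M_1)^{1/n}$ by \eqref{MH}. Since
$\mu(M_1)\ge\vol(M_1)^{1/n}$, the lattice $M_1$ contains at most $(2n^{9/2}+1)^n$ such
vectors. The lattice $N_0:=\Lambda v$ is contained in $L\cap M_1$ and has index at
most $n^{9n/2}$ in $M_1$. The same argument for the duals of $L$ and $M_1$ gives
$M_0\supseteq L+M_1$ with $[M_0:M_1]\le n^{9n/2}$, again with at most
$(2n^{9/2}+1)^n$ possibilities.
\end{proof}

\section{Counting lattices}\label{counting}

We describe a $G$-lattice by choosing generators greedily, in the spirit of Sims'
enumeration of $p$-groups \cite{Sims}. What is left at the end is a module in which all
orbits are small. It is treated in the same spirit as groups with boundedly finite
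conjugacy classes \cite{Neu}. Until Theorem \ref{JZ} we assume that $n\ge16^{20}$ and
that $G$ is generated by $e\le2\log n+1$ elements.

\begin{definition}
For a $G$-lattice $N$ the \emph{size} of a coset $u+N\in V/N$ is
$\log[\Lambda u+N:N]$.
\end{definition}

\begin{lemma}\label{small}
For $1\le s\le n^{1/5}$ at most $2^{2n(1+\log s)}$ cosets in $V/N$ have size at most $s$.
\end{lemma}

\begin{proof}
Let $u+N$ have size at most $s$, and let $J$ be the annihilator of
$C:=(\Lambda u+N)/N$ in $\Lambda$. This two-sided ideal is determined by the abelian
group $C$ and $e$ of its endomorphisms. There are at most $2^{2s}$ abelian groups of
order at most $2^s$, and $|\End(C)|\le2^{s^2}$. So there are at most
$2^{2s+es^2}\le2^n$ possibilities for $J$.

Put $t:=\lfloor s^2\rfloor+1\le\dim A$ and choose $t$ linearly independent elements of
$G$. As $|\Lambda/J|<2^t$, two of their $2^t$ subset sums are congruent modulo $J$. The
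difference is a nonzero $y\in J$ of operator norm at most $t\le2s^2$. The set
$X:=\{x\in V\mid Jx\subseteq N\}$ is a $G$-lattice that contains $N$ and $u$, and
$yX\subseteq N$. By Lemma \ref{index} we have $[X:N]\le(2s^2)^n$.
\end{proof}

\begin{proposition}\label{container}
Let $16\le B\le n^{1/20}$. There is a set of at most $2^{O(n^2\eps(B))}$ pairs $(H,N)$,
where $H$ is a normal subgroup of index at most $2B$ in $G$ and $N$ is a $G$-lattice,
with the following property. Every $G$-lattice is isomorphic to some $L$ such that
$N\subseteq L$ and $L/N\le F(H,N)$ for one of these pairs.
\end{proposition}

\begin{proof}
By Proposition \ref{box} we may fix $(N_0,M_0)$ and consider the $G$-lattices $L$ between
$N_0$ and $M_0$. Given $N_i\subseteq L$, choose a coset $u_i+N_i\in L/N_i$ of maximal
size $\sigma_i$. If $\sigma_i>\log B$, put $N_{i+1}:=N_i+\Lambda u_i$. Otherwise stop and
put $N_*:=N_i$. The $\sigma_i$ do not increase, and step $i$ lowers $\log[L:N_i]$ by
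$\sigma_i$. We first bound the number of possibilities for $N_*$.

There are at most $9n^{4/5}\log n$ steps with $\sigma_i>n^{1/5}$, and in each of them
there are at most $[M_0:N_0]\le n^{9n}$ choices. This gives $2^{O(n^{9/5}\log^2n)}$
possibilities.

Next let $s=2^{-j}n^{1/5}>\log B$ for some integer $j\ge0$, and consider the steps with
$s/2<\sigma_i\le s$. At the first of them all elements of $L/N_i$ have size at most $s$,
so $\log[L:N_i]\le2n(1+\log s)$ by Lemma \ref{small}. Hence there are at most
$4n(1+\log s)/s$ such steps. By the same lemma each of them has at most $2^{2n(1+\log s)}$
choices. Summing over $j$, the logarithm of the number of choices is at most
$$\sum_s 8n^2\,\frac{(1+\log s)^2}{s}=O(n^2\eps(B)).$$
Prescribing the number of steps in each of the $O(\log n)$ ranges costs a factor
$2^{O(\log^2n)}$. Altogether there are $2^{O(n^2\eps(B))}$ possibilities for $N_*$.

In $P:=L/N_*$ every $G$-orbit has at most $B$ elements. So a proportion at least $1/B$ of
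the pairs $(g,x)\in G\times P$ satisfy $gx=x$. For fixed $g$ this proportion is
$1/|(g-1)P|$. Therefore
$$S:=\{g\in G\mid |(g-1)P|\le2B\}$$
has at least $|G|/(2B)$ elements. The set $S$ contains $1$ and is closed under inversion
and conjugation. It generates a normal subgroup $H$ of index at most $2B$. Every element
of $H$ is a product of at most $6B$ elements of $S$. Indeed, the translates of $S$ by
every third vertex of a geodesic in the Cayley graph are disjoint. By Schreier's lemma $H$
is generated by at most $2Be$ elements, and hence by at most $12B^2e$ elements $g_l\in S$.
So the $G$-submodule
$$P_1:=\sum_{h\in H}(h-1)P=\sum_l(g_l-1)P$$
satisfies $\log|P_1|\le12B^2e\log(2B)=O(n^{1/10}\log^2n)$.

Let $N$ be the preimage of $P_1$ in $L$. Then $H$ acts trivially on $L/N$. The lattice $N$
arises from $N_*$ by adjoining at most $\log|P_1|$ vectors of $M_0$. So for given $N_*$
there are $2^{O(n^{11/10}\log^3n)}$ possibilities for $N$. Finally $H$ is the kernel of a
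permutation representation of degree at most $2B$, which leaves $2^{O(Be\log B)}$
possibilities for $H$.
\end{proof}

\begin{theorem}\label{JZ}
Let $V$ be an irreducible rational representation of degree $n\geq3$ of a finite group $G$,
and let $h$ be the number of isomorphism classes of $G$-lattices in $V$.
\begin{enumerate}
\item[(a)] $\log h\le n^2/16+O(n^2\eps(n))$.
\item[(b)] If $n$ has a prime divisor $q\geq3$, then $\log h=O(n^2\eps(q))$.
\end{enumerate}
\end{theorem}

\begin{proof}
We may assume that $G$ is faithful. By the Jordan--Zassenhaus theorem $h$ is bounded when
$n$ is bounded, so let $n\ge16^{20}$. Let $G_0$ be the subgroup from Lemma \ref{few}. Every
$G$-lattice is a $G_0$-lattice, and for both groups the isomorphism classes are the
$D^\times$-orbits. So we may replace $G$ by $G_0$. Proposition \ref{container}, Lemma
\ref{norm}(c) and Corollary \ref{normal}(a) give
$$\log h\le\tfrac14\max_{(H,N)}\|F(H,N)\|^2+3n+O(n^2\eps(B)).$$
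For (a) take $B=n^{1/20}$ and use $\|F(H,N)\|\le n/2$. In (b) we may assume $q\ge64$, by (a).
Take $B=\min(n^{1/20},q/4)$. Then $q^{1/20}\le B\le q$, so $\eps(B)=O(\eps(q))$. As $2B<q$,
Corollary \ref{normal}(b) applies.
\end{proof}

\section{Maximal finite subgroups}\label{maxfin}

To pass from one rational representation to all of them we use
\cite[Proposition 6.1]{JP}: there is an absolute constant $c$ such that for every prime
$\ell$ the group $\GL_j(\FF_\ell)$ has at most $\ell^{cje}$ conjugacy classes of irreducible
subgroups generated by $e$ elements.

\begin{lemma}\label{rational}
The irreducible finite subgroups of $\GL_n(\QQ)$ that can be generated by at most $2\log n+1$
elements form at most $2^{O(n\log^2n)}$ conjugacy classes.
\end{lemma}

\begin{proof}
Choose a prime $\ell$ with $n+1<\ell\le2n+2$. It does not divide the order of any such group
$G$. Reduce a $G$-lattice modulo $\ell$, and let $U$ be an irreducible summand. The Brauer
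character of $U$ contains a complex constituent $\chi$ of $\QQ^n$. All these constituents are
Galois conjugate. So $\chi$ is faithful, and $\QQ^n$ is the only irreducible rational
representation that contains $\chi$. Hence $G$ embeds in $\GL(U)$, and the conjugacy class of
the image determines the class of $G$ in $\GL_n(\QQ)$. Now apply the theorem quoted above for
each $j=\dim U\le n$.
\end{proof}

\begin{theorem}\label{main}
For $n\geq3$ the number $m(n)$ of conjugacy classes of irreducible maximal finite subgroups of
$\GL_n(\ZZ)$ satisfies
$$\log m(n)\le\frac{n^2}{16}+O\Big(\frac{n^2(\log\log n)^2}{\log n}\Big).$$
If $n$ has a prime divisor $q\geq3$, then $\log m(n)=O(n^2\eps(q))$.
\end{theorem}

\begin{proof}
Let $G\le\GL_n(\ZZ)$ be irreducible and maximal finite, and let $G_0$ be as in Lemma \ref{few}.
The elements of $\GL_n(\ZZ)$ that fix all $G_0$-invariant quadratic forms make up a finite
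group. This group contains $G$, so it equals $G$. Hence the class of $G_0$ in $\GL_n(\ZZ)$
determines that of $G$. By Lemma \ref{rational} there are $2^{O(n\log^2n)}$ possibilities for
the class of $G_0$ in $\GL_n(\QQ)$. Within one rational class, the integral class is determined
by the isomorphism class of the $G_0$-lattice $\ZZ^n$. Theorem \ref{JZ} completes the proof.
\end{proof}

\begin{remark}
Maximality was used only to recover $G$ from its invariant forms. So the same bounds hold for
the conjugacy classes of all irreducible groups that are full automorphism groups of Euclidean
lattices of rank $n$.
\end{remark}

\section{Examples}\label{examples}

We now show that the constant $1/16$ cannot be improved.

\medskip\noindent{\bf Example 1.}
Let $n=2^a$ with $a\ge2$ and write $\QQ^n=(\QQ^2)^{\otimes a}$. Let $E$ be the group generated
by the $2a$ matrices that act as
$$\begin{pmatrix}0&1\\1&0\end{pmatrix}\quad\text{or}\quad
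 \begin{pmatrix}1&0\\0&-1\end{pmatrix}$$
on one tensor factor and trivially on the others. This is the extraspecial group $2^{1+2a}_+$.
It is orthogonal and absolutely irreducible.

Following \cite{NRS}, let $\mathcal B_1$ be the $\ZZ[\sqrt2]$-lattice with basis $(1,1)$,
$(\sqrt2,0)$ and put $\mathcal B:=\mathcal B_1^{\otimes a}$. The two matrices above preserve
$\mathcal B_1$ and act trivially on $\mathcal B_1/\sqrt2\,\mathcal B_1$. So $E$ acts trivially
on $\mathcal B/\sqrt2\,\mathcal B$, and hence on $L/L'$, where
$$L:=\mathcal B\cap\QQ^n,\qquad L':=\sqrt2\,\mathcal B\cap\QQ^n$$
are Barnes--Wall lattices. The tensor basis of $\mathcal B$ has the form
$\sqrt2^{\,|I|}u_I$, where $I\subseteq\{1,\dots,a\}$ and the $u_I$ are a basis of $\QQ^n$. Thus
$$L=\bigoplus_I2^{\lceil|I|/2\rceil}\ZZ u_I,\qquad
 L'=\bigoplus_I2^{\lceil(|I|+1)/2\rceil}\ZZ u_I,\qquad L/L'\cong\FF_2^{\,n/2}.$$
In particular $\|F(E,L')\|\geq n/2$, so Theorem \ref{half} is sharp.

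There are more than $2^{n^2/16}$ subspaces of dimension $n/4$ in $L/L'$. Their preimages are
distinct $E$-lattices of equal covolume. Since $\End_E(\QQ^n)=\QQ$, they are pairwise
non-isomorphic. So the main term in Theorem \ref{JZ}(a) is sharp. For instance, in dimension
$64$ the group $E$ has more than $2^{256}$ isomorphism classes of invariant lattices.

\medskip\noindent{\bf Example 2.}
Let $n=2^ar$ with $a\ge2$ and $r$ odd. With $E$, $L$ and $L'$ in dimension $2^a$ as above, the
wreath product $G:=E\wr C_r$ is orthogonal and absolutely irreducible on $\QQ^n$. It is generated
by $2a+1$ elements. It acts through $C_r$ on
$$L^r/(L')^r\cong\FF_2[C_r]^{\,b},\qquad b:=2^{a-1}.$$
The algebra $\FF_2[C_r]$ is a product of fields whose orders have product $2^r$. Choosing a
subspace of dimension $b/2$ over each of these fields gives a family $\mathcal X$ of at least
$2^{rb^2/4}=2^{n^2/(16r)}$ $G$-lattices, all of the same covolume.

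\begin{proposition}\label{lower}
If $n=2^ar$ with $a\geq2$ and $r$ odd, then
$$\log m(n)\ge\frac{n^2}{16r}-O(n\log^2n).$$
\end{proposition}

\begin{proof}
For $X\in\mathcal X$ let $\Aut(X)$ be the group of orthogonal maps that preserve $X$. It contains
$G$, so up to scalars it fixes only one quadratic form. Hence it is an irreducible maximal finite
subgroup of $\GL(X)\cong\GL_n(\ZZ)$.

Suppose that $X'\in\mathcal X$ gives the same conjugacy class as $X$. Then there is some
$\phi\in\GL_n(\QQ)$ with $\phi X'=X$ and $\phi G\phi^{-1}\le\Aut(X)$. By Schur's lemma and
$|\det\phi|=1$, the images in $\Aut(X)$ of the $2a+1$ generators of $G$ determine $\phi$ up to
sign. So they determine $X'$. Minkowski's bound for the order of a finite subgroup of
$\GL_n(\QQ)$ gives $\log|\Aut(X)|=O(n\log n)$. Therefore at most
$|\Aut(X)|^{2a+1}=2^{O(n\log^2n)}$ members of $\mathcal X$ give the same class.
\end{proof}

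Together with Theorem \ref{main} this proves the result announced in the introduction.

\begin{corollary}\label{limit}
As $n$ runs through the powers of $2$,
$$m(n)=2^{n^2/16+o(n^2)}.$$
Over all $n$, the quotient $\log m(n)/n^2$ has upper limit $1/16$, and it tends to $0$ along a
set of integers of density one.
\end{corollary}

\begin{proof}
Only the last assertion needs a comment. It follows from the second part of Theorem \ref{main},
because the largest prime divisor of $n$ tends to infinity along a set of density one.
\end{proof}

For fixed odd $r>1$ and $n=2^ar$ our bounds show that $\log m(n)$ has order $n^2$. They leave open
whether the constant $1/(16r)$ in Proposition \ref{lower} is the right one.

\begin{thebibliography}{99}

\bibitem{BL} G. M. Bergman, H. W. Lenstra, Subgroups close to normal subgroups.
J. Algebra 127 (1989), 80--97.

\bibitem{But} L. M. Butler, Subgroup lattices and symmetric functions.
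Mem. Amer. Math. Soc. 112 (1994), no. 539.

\bibitem{Atlas} J. H. Conway, R. T. Curtis, S. P. Norton, R. A. Parker, R. A. Wilson,
Atlas of finite groups. Oxford University Press, 1985.

\bibitem{CN} R. Coulangeon, G. Nebe, Maximal finite subgroups and minimal classes.
arXiv:1304.2597.

\bibitem{Gra} D. R. Grayson, Reduction theory using semistability.
Comment. Math. Helv. 59 (1984), 600--634.

\bibitem{Gr} R. L. Griess, Pieces of $2^d$: existence and uniqueness for Barnes--Wall and
Ypsilanti lattices. arXiv:math/0403480.

\bibitem{HN} S. Hu, G. Nebe, Strongly perfect lattices sandwiched between Barnes--Wall
lattices. arXiv:1805.01196.

\bibitem{JP} A. Jaikin-Zapirain, L. Pyber, Random generation of finite and profinite groups
and group enumeration. Ann. of Math. 173 (2011), 769--814.

\bibitem{KP} D. Kazhdan, A. Polishchuk, Almost invariant subspaces and operators.
arXiv:2107.08085.

\bibitem{Ne} G. Nebe, Finite subgroups of $\GL_n(\QQ)$ for $25\le n\le31$.
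Comm. Algebra 24 (1996), 2341--2397.

\bibitem{NP} G. Nebe, W. Plesken, Finite rational matrix groups.
Mem. Amer. Math. Soc. 116 (1995), no. 556.

\bibitem{NRS} G. Nebe, E. M. Rains, N. J. A. Sloane, The invariants of the Clifford groups.
Des. Codes Cryptogr. 24 (2001), 99--121.

\bibitem{Neu} B. H. Neumann, Groups covered by permutable subsets.
J. London Math. Soc. 29 (1954), 236--248.

\bibitem{Pl} W. Plesken, Finite unimodular groups of prime degree and circulants.
J. Algebra 97 (1985), 286--312.

\bibitem{PP} W. Plesken, M. Pohst, On maximal finite irreducible subgroups of $\GL(n,\ZZ)$,
I--V. Math. Comp. 31 (1977) and 34 (1980).

\bibitem{PR} A. Polishchuk, J. Ryan, Almost invariant elements in modular lattices and
subspaces. arXiv:2612.00906.

\bibitem{Reiner} I. Reiner, Maximal orders. Academic Press, 1975.

\bibitem{Rysh} S. S. Ry\v{s}kov, On maximal finite groups of integer $n\times n$ matrices.
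Dokl. Akad. Nauk SSSR 204 (1972), 561--564.

\bibitem{Sam} I. Samet, On the number of finite subgroups of a lattice. arXiv:1209.2484.

\bibitem{Schw} R. L. E. Schwarzenberger, Crystallography in spaces of arbitrary dimension.
Proc. Cambridge Philos. Soc. 76 (1974), 23--32.

\bibitem{Sims} C. C. Sims, Enumerating $p$-groups.
Proc. London Math. Soc. 15 (1965), 151--166.

\bibitem{Sou} B. Souvignier, Irreducible finite integral matrix groups of degree 8 and 10.
Math. Comp. 63 (1994), 335--350.

\end{thebibliography}

\end{document}
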